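\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\begin{document}

\title[An almost quartic lower bound for the piecewise linear Hilbert number]{An almost quartic lower bound for the Hilbert number\\ of piecewise linear vector fields\\ with algebraic discontinuity set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CL(n)$ be the largest number of crossing limit cycles of a planar piecewise linear vector field whose two zones are separated by a branch of an algebraic curve of degree $n$. Problem 18 in Gasull's list of open problems asks for better lower bounds for $\CL(n)$. The best one available, due to Novaes, is asymptotic to $n^2/4$. We prove that $\CL(n)\geq n^{4-o(1)}$. The main tool is a locally decodable code over the real numbers, which allows the zeros of one polynomial to be reproduced on many disjoint intervals. We also prove that $\CL(n)$ is finite for every $n$, with $\CL(n)\leq 2^{\CO(n^4)}$. Combined with a realization theorem of Liu, Qin and Sun, our construction gives the lower bound $n^{4-o(1)}$ for the classical Hilbert number as well.
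\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

How many limit cycles can a planar polynomial vector field of degree $n$ have? This question belongs to Hilbert's sixteenth problem, and the supremum it asks for is the \emph{Hilbert number} $\CH(n)$. For three decades the best lower bounds had the order $n^2\log n$ found by Christopher \& Lloyd \cite{CL95}. In recent preprints this order was raised to $n^2\log^2n$ by Qin \& Sun \cite{QS26} and to $n^{2.221}$ by Liu, Qin \& Sun \cite{LQS26}. A proof that $\CH(n)$ is finite has been announced in \cite{OAI26}.

For discontinuous vector fields the question is already difficult in degree one. With two linear zones separated by a straight line, three limit cycles can occur \cite{LP12}, there are never more than eight \cite{CFN23}, and Xu \& Yu \cite{XY26} have announced that three is the maximum. If the separating curve is arbitrary, no bound exists, as conjectured by Braga \& Mello \cite{BM14} and proved by Novaes \& Ponce \cite{NP15}. This leads one to consider algebraic curves of a given degree.

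By a \emph{branch of degree $n$} we mean a connected component $\Sigma$ of $\{f=0\}\subset\R^2$, where $f$ is a polynomial of degree at most $n$ and $\nabla f\neq0$ on $\Sigma$. It divides the plane into two zones $\Sigma^{\pm}$, on which affine vector fields $X^{\pm}$ are given. A point of $\Sigma$ is a \emph{crossing point} if $(X^+f)(X^-f)>0$ there, and orbits are concatenated at such points as in \cite{F88}. A \emph{crossing limit cycle} is a periodic orbit that meets $\Sigma$, does so only at crossing points, and is isolated among such orbits. The supremum of the number of crossing limit cycles, over all $\Sigma$ and $X^\pm$, is denoted by $\CL(n)$.

Gasull, Torregrosa \& Zhang \cite{GTZ20} proved that $\CL(n)\geq[n/2]$, and Andrade et al.\ \cite{ACCN21} obtained better estimates in low degree. Gasull \cite[Problem 18]{G21} asked for improvements. In response, Novaes \cite{N22} proved that
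\[
\CL(2k)\geq k^2+2k+1\quad\text{and}\quad\CL(2k+1)\geq k^2+2k+3\qquad(k>1).
\]
To our knowledge, this is still the best general lower bound. Our main result doubles its exponent.

\begin{mtheorem}\label{main}
There is a constant $C>0$ such that, for all sufficiently large $n$,
\begin{equation}\label{eq:main}
\CL(n)\geq n^4\exp\big(-C(\log n)^{3/4}(\log\log n)^{1/4}\big).
\end{equation}
In particular, $\CL(n)\geq n^{4-o(1)}$.
\end{mtheorem}

In our examples the limit cycles are hyperbolic and the branch is unbounded. Since the whole system has only $\CO(n^2)$ coefficients, the limit cycles far outnumber the parameters. An argument that obtains one cycle from each parameter, like the Chebyshev argument of \cite{N22}, cannot detect this. The estimate \eqref{eq:main} is asymptotic and does not improve the known bounds for small $n$.

In the opposite direction, we show that the problem has a finite answer in every degree.

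\begin{mtheorem}\label{finite}
There is a constant $C>0$ such that $\CL(n)\leq2^{Cn^4}$ for every $n\geq1$.
\end{mtheorem}

The exact growth of $\CL(n)$ remains open, and we do not know whether it is polynomial. The exponent $4$ is the limit of our method, which counts the zeros of a piecewise polynomial function with $\CO(n^2)$ pieces of degree $\CO(n^2)$.

The core of the construction is one-dimensional, and it also applies to smooth vector fields. The next result uses a realization theorem from the preprint \cite{LQS26}, quoted below as Theorem \ref{host}. Theorems \ref{main} and \ref{finite} do not depend on it.

\begin{mtheorem}\label{smooth}
The lower bound \eqref{eq:main} also holds with $\CH(n)$ in place of $\CL(n)$.
\end{mtheorem}

Section \ref{sec:stairs} shows that a branch of degree $\CO(\sqrt N)$ can produce, as an approximate return map, any composition of $N$ maps of a certain elementary kind. Section \ref{sec:proof} constructs such compositions with $N^{2-o(1)}$ hyperbolic fixed points and proves the three theorems. The same division into two steps is used for smooth vector fields in \cite{LQS26}, where compositions of $N$ power maps with about $N^{1.11}$ fixed points are obtained by a different mechanism.

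\section{Staircase orbits and their transition maps}\label{sec:stairs}

A fixed point $t$ of a one-dimensional map $W$ is \emph{hyperbolic} if $W'(t)\neq1$. Such points persist under $C^1$-small perturbations. We shall also use repeatedly the following consequence of the implicit function theorem, for a vector field equal to $X^\pm$ on $\{\pm f>0\}$.

\begin{itemize}
\item[{\bf (P)}] Consider a compact arc of orbit, with ends off $\{f=0\}$, that meets $\{f=0\}$ only at crossing points. If $f$ and $X^\pm$ undergo a $C^1$-small perturbation near the arc, then the arc and its crossing points persist, and the transition map along it changes little in the $C^1$ topology. If the data depend smoothly on parameters, so does the transition map.
\end{itemize}

Given a polynomial $f$, consider the vector field equal to $(1,0)$ on $\{f<0\}$ and to $(0,1)$ on $\{f>0\}$. Its crossing points are the zeros of $f$ at which $f_xf_y>0$. A \emph{staircase} of $f$ is an orbit that comes from $x=-\infty$ along a horizontal half-line, meets $\{f=0\}$ only at finitely many crossing points, called its \emph{vertices}, and goes to $x=+\infty$ along another horizontal half-line. The transition map along a staircase, from the entrance height to the exit height, is denoted by $T_f$.

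A \emph{block} is a polynomial $f$ of degree at most $4$ such that $\{f=0\}$ is a disjoint union of two or four graphs of decreasing diffeomorphisms of $\R$, $f_xf_y>0$ on these graphs, and $f<0$ to the left of all of them. In this case every height is the entrance height of a staircase, which crosses each graph once, and $T_f$ is an increasing diffeomorphism of $\R$. A map is \emph{elementary} if it differs by a constant from $T_f$ for some block $f$. Since blocks can be translated vertically, this class is invariant under composition with translations on either side.

For $\lambda>0$, let $\psi_\lambda(t)=\lambda t$ for $t\geq0$ and $\psi_\lambda(t)=t/\lambda$ for $t\leq0$. A \emph{corner map} is a map $t\mapsto\psi_\lambda(t-c)+c'$. Its \emph{corner} is $c$, unless $\lambda=1$, in which case it has none. The inverse of a corner map is a corner map.

\begin{lemma}\label{lem:elem}
The following statements hold.
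\begin{itemize}
\item[(a)] Let $\phi(t)=(\alpha+\beta t)/(1+\theta t^2)$ with $\theta>0$. Then $t\mapsto t+\e\phi(t)$ is elementary for small $|\e|$.
\item[(b)] Every corner map is a limit of elementary maps, in the $C^1$ topology on compact sets not containing its corner.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\phi$ and $\phi'$ are bounded,
\[
f=-(1+\theta y^2)\big(x+y+\e\phi(y)\big)(x+y-1)
\]
is a block for small $|\e|$, and $T_f(y)=y+\e\phi(y)+1$. This proves (a), and also (b) for translations.

It remains to approximate $\psi_\lambda$ and $\psi_{1/\lambda}$ for $\lambda>1$. Put $q=(x+y)(x+\lambda y)$. On each hyperbola $q=c>0$ the two factors have the same sign. Hence $q_xq_y>0$ there, and both components are graphs of decreasing diffeomorphisms of $\R$.

Thus $\delta-q$ is a block for $\delta>0$. When $\delta=0$, an orbit entering at height $y>0$ turns at $x=-\lambda y$ and leaves at height $\lambda y$. One entering at height $y<0$ turns at $x=-y$ and leaves at height $y/\lambda$. By (P), $T_{\delta-q}\to\psi_\lambda$ away from $0$ as $\delta\to0$.

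Next take the block $f=-(q-\delta)(q-R^2)$, with $R$ large. Let $y=b(x)$ be the upper component of $q=1$, and put $\mu=-b'(0)>0$. The components of $q=R^2$ are $y=\pm R\,b(\pm x/R)$. An orbit entering at height $-R\,b(0)+t$ therefore turns upward at $x=-t/\mu+\CO(1/R)$. It then moves horizontally between the two components of $q=\delta$, to an abscissa $x'$. As above, the map $x\mapsto x'$ tends to $\psi_\lambda$ when $\delta\to0$. Finally, the orbit leaves at height $R\,b(0)-\mu x'+\CO(1/R)$. All these approximations hold in $C^1$. Consequently, as $\delta\to0$ and $R\to\infty$,
\[
T_f\big(t-R\,b(0)\big)-R\,b(0)\longrightarrow-\mu\,\psi_\lambda(-t/\mu)=\psi_{1/\lambda}(t)
\]
away from $t=0$.
\end{proof}

The following theorem converts fixed points into limit cycles. Its proof is given in the Appendix.

\begin{theorem}\label{real}
Let $r$ be a positive integer. Suppose that a composition of at most $r^2$ elementary maps has $Z$ hyperbolic fixed points. Then some piecewise linear vector field, with two zones separated by an unbounded branch of degree $47r$, has at least $Z$ hyperbolic crossing limit cycles.
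\end{theorem}

\section{Proof of the main results}\label{sec:proof}

Sections \ref{sec:code} and \ref{sec:rep} contain the two algebraic tools. Section \ref{sec:prelim} turns them into maps with many fixed points. Theorems \ref{main}, \ref{finite} and \ref{smooth} are then proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}.

\subsection{A locally decodable code}\label{sec:code}

The next lemma encodes $K$ quantities by linear combinations, so that each quantity can be recovered in many ways from few of the combinations. Such encodings are known as locally decodable codes \cite{KT00}. Ours is modelled on the matching vector codes of Yekhanin \cite{Y08}, Efremenko \cite{E12}, and Dvir, Gopalan \& Yekhanin \cite{DGY11}, and the use of lattice points on a sphere goes back to Behrend \cite{B46}. To keep the code short, we decode along the digit vectors of a lattice point, rather than along the point itself.

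Write $[N]=\{0,\ldots,N-1\}$. Fix an integer $k\geq2$ and put
\[
h=k^2,\qquad K=k^{k^3-2k-2},\qquad m=k^{k+3},\qquad L=k^{k+5}.
\]

\begin{lemma}\label{lem:code}
There exist vectors $u_c\in\Z^h$ and $\sigma_{c,y}\in[L]^h$ and numbers $\pi_{c,y}\in\R$, for $c\in[K]$ and $y\in[m]^k$, such that for all $c,d\in[K]$ and $x\in\Z^h$,
\begin{equation}\label{eq:code}
\sum_{y\in[m]^k}\pi_{c,y}\,2^{-\langle u_c,x\rangle}\,2^{\langle u_d,\,x+\sigma_{c,y}\rangle}=\begin{cases}1,&d=c,\\0,&d\neq c.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The cube $[k^k]^h$ has $k^{k^3}$ points, and their squared norms belong to $[k^{2k+2}]$. Hence it contains $K$ distinct points $u_c$ with the same norm. Expand their coordinates in base $k$:
\[
u_c=\sum_{l\in[k]}k^lu_c^{(l)},\qquad u_c^{(l)}\in[k]^h.
\]
All the products $\langle u_d,u_c^{(l)}\rangle$ belong to $[m]$. Let $\Pi_{c,l}$ be the polynomial of degree less than $m$ such that, for $j\in[m]$, $\Pi_{c,l}(2^j)$ equals $1$ if $j=\langle u_c,u_c^{(l)}\rangle$ and $0$ otherwise. Define $\pi_{c,y}$ and $\sigma_{c,y}$ by
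\[
\prod_{l\in[k]}\Pi_{c,l}(s_l)=\sum_{y\in[m]^k}\pi_{c,y}\prod_{l\in[k]}s_l^{y_l},\qquad\sigma_{c,y}=\sum_{l\in[k]}y_lu_c^{(l)}.
\]
The coordinates of $\sigma_{c,y}$ are less than $k^2m=L$. The left-hand side of \eqref{eq:code} equals
\[
2^{\langle u_d-u_c,x\rangle}\prod_{l\in[k]}\Pi_{c,l}\big(2^{\langle u_d,u_c^{(l)}\rangle}\big),
\]
which is $1$ for $d=c$. If it is nonzero, then $\langle u_d-u_c,u_c^{(l)}\rangle=0$ for every $l$, and so $\langle u_d-u_c,u_c\rangle=0$. Thus $|u_d-u_c|^2=|u_d|^2-|u_c|^2=0$, that is, $d=c$.
\end{proof}

\subsection{Reproducing a polynomial from translates}\label{sec:rep}

Let $\CA$ be the algebra of operators on $\R[t]$ spanned by the translations $z^a$, $a\in\R$, where $(z^ap)(t)=p(t+a)$. These operators do not increase degrees.

We want to recover a polynomial $p$ many times from a few auxiliary polynomials, reading each of them further to the right every time it is used. For example, with $q(t)=p(t)+p(t+1)$, the three expressions
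\[
q(t-1)-p(t-1),\qquad p(t),\qquad q(t)-p(t+1)
\]
all equal $p(t)$. The next proposition shows that $P^{o(1)}$ auxiliary polynomials suffice to recover $p$ as many as $P$ times. The proof composes the code of Lemma \ref{lem:code} with itself, in the spirit of the composition of batch codes in \cite{IKOS04}.

\begin{proposition}\label{prop:rep}
Let $k\geq2$, $1\leq P\leq k^{k^4}$ and $M=k^{11k^3}$. There exist $G_1,\ldots,G_M\in\CA$ and real numbers $w_{ij}$ and $a_{ij}$ such that $a_{i1}<a_{i2}<\cdots<a_{iP}$ for every $i$, and
\begin{equation}\label{eq:rep}
\sum_{i=1}^Mw_{ij}\,z^{a_{ij}}G_i=1\qquad\text{for }j=1,\ldots,P.
\end{equation}
\end{proposition}

\begin{proof}
Let $J$ be a finite totally ordered set, whose elements we call times. A \emph{stream} over $J$ consists of:
\begin{itemize}
\item a finite ordered list of operators $G_c\in\CA$, called its cells;
\item a set $J'\subset J$ of active times;
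\item for each $j\in J'$, real numbers $w_j,a_j$ and a cell index $c_j$, such that $j\mapsto(a_j,c_j)$ is strictly increasing in the lexicographic order.
\end{itemize}
Its \emph{output} at time $j$ is $w_jz^{a_j}G_{c_j}$ if $j\in J'$, and $0$ otherwise. A \emph{schedule} is a family of streams over $J$ whose outputs add up to $1$ at every time. A stream can be \emph{split} according to any partition of its cells: each group of cells becomes a stream, active when $c_j$ belongs to that group. This does not change the total output.

We claim that a schedule over $J$ with $N$ streams of at most $K$ cells gives a schedule over $J\times[L]^h$ with at most $k^{10k^2}N$ streams of at most $K$ cells. Here $\Z^h$ and $J\times[L]^h$ are ordered lexicographically.

Consider one stream, and index its cells by $[K]$, adding zero cells if necessary. Choose $\e>0$ so small that $b_j=a_j+\e c_j$ is strictly increasing on $J'$. Define
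\[
H_\xi=\sum_{d\in[K]}2^{\langle u_d,\xi\rangle}z^{-\e d}G_d,\qquad\xi\in[2L]^h.
\]
For $j\in J'$, $c=c_j$ and $x\in[L]^h$, identity \eqref{eq:code} gives
\begin{equation}\label{eq:step}
w_jz^{a_j}G_c=\sum_{y\in[m]^k}w_j\pi_{c,y}2^{-\langle u_c,x\rangle}\;z^{b_j}H_{x+\sigma_{c,y}}.
\end{equation}
For each $y$, the map $(j,x)\mapsto(b_j,\,x+\sigma_{c_j,y})$ is strictly increasing on $J'\times[L]^h$. Indeed, $b_j$ increases with $j$, and the order of $\Z^h$ is invariant under translations. Hence the $y$th term of \eqref{eq:step} is the output at time $(j,x)$ of a stream with cells $H_\xi$ and active set $J'\times[L]^h$.

There are $m^k=k^{k^2+3k}$ such streams. Each has $(2L)^h\leq k^{k^3+6k^2}$ cells, so it splits into at most $k^{6k^2+2k+2}$ streams of at most $K$ cells. Since $7k^2+5k+2\leq10k^2$, the claim follows.

Start with one time and one stream, whose only cell is $1$, and apply the claim $k$ times. The resulting schedule has $L^{hk}\geq k^{k^4}$ times and at most $k^{10k^3}$ streams. Keep the first $P$ times and split every stream into single cells. This gives at most $k^{10k^3}K\leq M$ streams, and in each of them $a_j$ is strictly increasing on the active times. Extend $a_j$ to a strictly increasing sequence on all times, with $w_j=0$ at the inactive ones. Adding zero operators to reach the number $M$, we obtain \eqref{eq:rep}.
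\end{proof}

\subsection{A preliminary result}\label{sec:prelim}

\begin{proposition}\label{prop:fixed}
Let $k,P,M$ be as in Proposition \ref{prop:rep}. There exist polynomials $Q_1,\ldots,Q_{2M}$ of degree at most $P+1$, maps $g_1,\ldots,g_{2M}$, each a composition of at most $2P$ corner maps, and a compact interval $I$, with the following property.

Let $E_{i,\e}(t)=t+\e R_i(t)+\CO(\e^2)$ be smooth in $(\e,t)$ near $\{0\}\times I$, with $R_i$ sufficiently close to $Q_i$ in $C^1(I)$. Then, for small $\e\neq0$, the map
\begin{equation}\label{eq:word}
W_\e=\big(g_{2M}^{-1}\circ E_{2M,\e}\circ g_{2M}\big)\circ\cdots\circ\big(g_1^{-1}\circ E_{1,\e}\circ g_1\big)
\end{equation}
has $P^2$ hyperbolic fixed points. When $W_\e$ is evaluated at these points, no corner map is evaluated at its corner.
\end{proposition}

\begin{proof}
Take the data of Proposition \ref{prop:rep}, and $0<\delta<1/4$ such that $a_{i,j+1}-a_{ij}>4\delta$ for all $i,j$. Let $p$ be a polynomial of degree $P$ with $P$ simple zeros in $(-\delta,\delta)$. For $i\leq M$, let $Q_i$ be a primitive of $G_ip$, and put $Q_{M+i}=-Q_i$. For $\kappa>0$ such that $\kappa|w_{ij}|<\delta$ for all $i,j$, define
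\[
g_i(j+t)=a_{ij}+\kappa w_{ij}+t,\qquad g_{M+i}(j+t)=a_{ij}+t,\qquad|t|\leq\delta,\quad j=1,\ldots,P.
\]
Extend these maps continuously to $\R$, affinely between the $P$ intervals and with slope $1$ on the two remaining half-lines. They are increasing piecewise affine homeomorphisms with at most $2P$ corners.

Let $g$ be any increasing piecewise affine homeomorphism whose slopes at $\pm\infty$ have product $1$. If it has no corner, it is a translation. If its slope is multiplied by $\lambda^2$ at a corner $c$, then $g(t)=\tilde g(\psi_\lambda(t-c))$, where $\tilde g$ is of the same kind and its corners are the images of the other corners of $g$. By induction, each $g_i$ is a composition of at most $2P$ corner maps, and their corners are reached only from corners of $g_i$.

Let $\Phi=\sum_{i=1}^{2M}Q_i\circ g_i$. By \eqref{eq:rep}, as $\kappa\to0$,
\[
\frac{\Phi(j+t)}{\kappa}\longrightarrow\sum_{i=1}^Mw_{ij}\,(G_ip)(t+a_{ij})=p(t)\qquad\text{in }C^1([-\delta,\delta]).
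\]
Fix $\kappa$ so small that $\Phi$ has $P$ simple zeros in each interval $(j-\delta,j+\delta)$. Let $I$ contain all the sets $g_i([0,P+1])$. If each $R_i$ is close enough to $Q_i$ in $C^1(I)$, then $\sum_iR_i\circ g_i$ also has $P$ simple zeros in each of these intervals. Near those zeros all the $g_i$ are translations, so $W_\e$ is smooth there and
\[
W_\e(t)=t+\e\sum_{i=1}^{2M}R_i\big(g_i(t)\big)+\CO(\e^2).
\]
The implicit function theorem, applied to $(W_\e(t)-t)/\e$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:A}

In Proposition \ref{prop:fixed}, take
\[
R_i(t)=\frac{Q_i(t)}{\prod_{l=1}^{P+1}(1+l\theta t^2)}=\sum_{l=1}^{P+1}\phi_{il}(t),\qquad\phi_{il}(t)=\frac{\alpha_{il}+\beta_{il}t}{1+l\theta t^2},
\]
where $\theta>0$ is small and the sum is the partial fraction decomposition. Let $E_{i,\e}$ be the composition of the $P+1$ maps $t\mapsto t+\e\phi_{il}(t)$. Fix $\e\neq0$ so small that these maps are elementary, by Lemma \ref{lem:elem}(a), and that $W_\e$ has $P^2$ hyperbolic fixed points. By Lemma \ref{lem:elem}(b), the corner maps in \eqref{eq:word} can now be replaced by elementary maps without losing these fixed points. The resulting composition has at most $2M(4P+P+1)\leq12MP$ factors. Theorem \ref{real} therefore gives
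\begin{equation}\label{eq:explicit}
\CL(47r)\geq P^2\qquad\text{whenever}\quad P\leq k^{k^4}\quad\text{and}\quad12\,k^{11k^3}P\leq r^2.
\end{equation}

Given a large $n$, let $k$ be the least integer with $k^{k^4}\geq n^2$. Then $k^4\log k=\CO(\log n)$ and $\log k=\CO(\log\log n)$, so that
\begin{equation}\label{eq:M}
\log M=11\,(k^4\log k)^{3/4}(\log k)^{1/4}=\CO\big((\log n)^{3/4}(\log\log n)^{1/4}\big).
\end{equation}
Taking $r=\lfloor n/47\rfloor$ and $P=\lfloor r^2/(12M)\rfloor$ in \eqref{eq:explicit}, we obtain \eqref{eq:main}. \qed

\subsection{Proof of Theorem \ref{finite}}\label{sec:B}

We use Khovanskii's theory \cite{K91}, which has been applied to other piecewise linear problems in \cite{BT26,CFN23,CJLL26}. Analytic functions $v_1,\ldots,v_\ell$ on $\R^d$ form a \emph{Pfaffian chain} of degree $\alpha$ if every first partial derivative of $v_j$ is a polynomial of degree at most $\alpha$ in the coordinates and in $v_1,\ldots,v_j$. Consider finitely many polynomials of degree at most $\beta$ in the coordinates and in the chain. By \cite[Corollary 3.3]{GV04}, their common zero set has at most
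\begin{equation}\label{eq:pfaff}
2^{\ell^2+1}\big(2d(\alpha+\beta)\big)^{d+\ell}
\end{equation}
connected components. To apply this, we must bound the number of arcs of a crossing periodic orbit $\gamma$, and the winding of each arc.

Since $\Sigma$ is connected and nonsingular, it lies in the zero set of one irreducible factor of $f$. If $\gamma$ exists, then $X^+f$ does not vanish identically on $\Sigma$, so by B\'ezout's theorem it has at most $n^2$ zeros there. They divide $\Sigma$ into at most $n^2+1$ arcs, each of which can be crossed in only one direction. Consecutive crossings of a Jordan curve along an arc have opposite directions. Hence $\gamma$ meets each arc at most once, and it has an even number $s\leq n^2+1$ of crossing points.

Suppose that $X^+$ or $X^-$ has eigenvalues $a\pm i\omega$ with $\omega>0$. Let $\gamma(t)$, $0\leq t\leq\tau$, be an arc of this field between consecutive crossing points. We claim that
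\begin{equation}\label{eq:wind}
\omega\tau<2\pi(n+2).
\end{equation}
This is clear if $a=0$, so let $a\neq0$ and $T=2\pi/\omega$. For $0<t<\tau-T$, the turn $\gamma([t,t+T])$ and the open radial segment $I_t$ joining its ends form a Jordan curve, which separates $\gamma(0)$ from $\gamma(\tau)$. The connected set $\Sigma$ contains these two points and misses the turn, so it meets $I_t$. Suppose that \eqref{eq:wind} fails, and choose $t\in(0,T)$ such that $f$ does not vanish identically on the line containing $I_t$. Then $f$ has a zero on each of the $n+1$ disjoint segments $I_t,I_{t+T},\ldots,I_{t+nT}$ of this line, which is impossible.

Let $\varphi^\pm$ be the flows of $X^\pm$. For each even $s\leq n^2+1$, consider the system
\begin{equation}\label{eq:closing}
f(p_j)=0,\qquad\varphi^{\pm}_{\tau_j}(p_j)=p_{j+1},\qquad j\in\Z/s\Z,
\end{equation}
with alternating signs. If a field has real eigenvalues $\lambda_1,\lambda_2$, then its flow is a polynomial of bounded degree in $p$, $\tau$, $e^{\lambda_1\tau}$ and $e^{\lambda_2\tau}$. In the complex case, \eqref{eq:wind} allows the substitution $\omega\tau=4(n+2)\arctan u$, with $u\in\R$. The functions $v=(1+u^2)^{-1}$, $\arctan u$ and $e^{a\tau}$ form a Pfaffian chain of degree $3$ in $u$, and
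\[
e^{i\omega\tau}=v^{2(n+2)}(1+iu)^{4(n+2)}.
\]
Thus \eqref{eq:pfaff} applies to \eqref{eq:closing} with $d=3s$, $\ell\leq3s$, $\alpha=3$ and $\beta=\CO(n)$. The solution set has $2^{\CO(n^4)}$ components.

A crossing limit cycle with $s$ crossing points gives a solution of \eqref{eq:closing}. By transversality, every nearby solution describes a nearby crossing periodic orbit, so this solution is isolated. Different cycles give different solutions, and summing over $s$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{smooth}}\label{sec:C}

We use the following result in place of Theorem \ref{real}.

\begin{theorem}[{\cite[Theorem 2.10]{LQS26}}]\label{host}
Let $W$ be a composition of $N$ maps $x\mapsto a_j+c_jx^{\nu_j}$, with $a_j\in\R$, $c_j,\nu_j>0$ and $\nu_1\cdots\nu_N=1$. Assume that all the partial compositions are positive on a compact interval contained in $(0,\infty)$, and that $W$ has $Z$ hyperbolic fixed points in its interior. Then some planar polynomial vector field of degree at most $20\max\{2,\lceil\sqrt N/2\rceil\}$ has $Z$ hyperbolic limit cycles.
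\end{theorem}

Call $t\mapsto a+c(t+b)^\nu$, with $c,\nu>0$ and $t>-b$, a \emph{power map}. In Proposition \ref{prop:fixed}, take $b$ large and
\[
R_i(t)=\frac{Q_i(t)}{(1+t/b)^{P+1}}=\sum_{l=0}^{P+1}\frac{\alpha_{il}}{(t+b)^l}.
\]
Let $E_{i,\e}$ be the composition of the $P+2$ maps
\[
t\mapsto\big((t+b)^{l+1}+(l+1)\alpha_{il}\,\e\big)^{1/(l+1)}-b=t+\e\,\frac{\alpha_{il}}{(t+b)^l}+\CO(\e^2),
\]
each of which consists of two power maps. Fix a small $\e\neq0$.

Away from $t=0$ we have, locally in $C^1$,
\[
\psi_\lambda(t)=\lim_{\mu\to\infty}\frac1{\lambda\mu}\log\big((1+e^{\mu t})^{\lambda^2}-1\big).
\]
For fixed $\mu$, the functions $e^{\mu t}$ and $\log s$ are the local $C^1$ limits of $(1+\mu t/R)^R$ and $R(s^{1/R}-1)$ as $R\to\infty$. So each corner map in \eqref{eq:word} can be replaced by three power maps. To make the product of all the exponents equal to $1$, append the power map $t\mapsto R\big((1+t/R)^\nu-1\big)/\nu$ with the required $\nu$, which tends to the identity as $R\to\infty$.

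We obtain a composition of $N\leq2M(12P+2P+4)+1\leq37MP$ power maps $t\mapsto a_j+c_j(t+b_j)^{\nu_j}$ with $P^2$ hyperbolic fixed points. In the variable $x=t+b_1$, it is the composition of the maps $x\mapsto(a_j+b_{j+1})+c_jx^{\nu_j}$, where $b_{N+1}=b_1$. The partial compositions are positive near the least of these fixed points, and hence also to its right, because all the maps are increasing. Theorem \ref{host} gives $P^2$ limit cycles in degree $\CO(\sqrt{MP})$. Choose $k$ as in Section \ref{sec:A} and $P=\lfloor cn^2/M\rfloor$, with $c>0$ a small absolute constant. The result follows from \eqref{eq:M}. \qed

\section*{Appendix: Construction of the discontinuity curve}

Here we prove Theorem \ref{real}. Let $W$ be the given composition. Adding identity maps, we may assume that it has exactly $r^2$ factors. Translating the corresponding blocks vertically, one after another, we obtain blocks $f_1,\ldots,f_{r^2}$ and a constant $S_0$ such that
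\[
T_{f_{r^2}}\circ\cdots\circ T_{f_1}=W+S_0.
\]

Call a polynomial $F$ \emph{good} if it is negative in the strip $0\leq y\leq r+2$ for large $|x|$, and has $Z$ staircases in the interior of this strip whose entrance heights $y_1,\ldots,y_Z$ are distinct and satisfy
\[
T_F(y_i)=y_i+S,\qquad T_F'(y_i)\neq1,
\]
for a common $S>0$. The vertices of these staircases will be called the vertices of $F$. By (P), goodness survives small perturbations that keep $F$ negative on fixed ends of the strip.

\subsection*{Step 1. Placing the blocks on a grid}

Let
\[
f_0=-\prod_{j=1}^r(x+y-c_j)(x+y-c_j-1),\qquad c_j=(j+1)r+j+\tfrac12.
\]
The staircase $\Gamma$ of $f_0$ that enters at height $1$ has horizontal sides at the heights $1,\ldots,r+1$. The transition across each vertical side is the translation by $1$. The horizontal sides contain the points $(jr+l,j)$, $1\leq j,l\leq r$. Denote these by $p_1,\ldots,p_{r^2}$ in their order along $\Gamma$, and note that $f_0<0$ on the closed disc of radius $1/4$ around each of them.

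The $p_\nu$ form a square grid in the coordinates $(x-ry,y)$. They are the only zeros of
\[
\Omega=U(x-ry)^2+U(y)^2,\qquad U(u)=\prod_{l=1}^r(u-l),
\]
and $\Omega(p_\nu+q)=\omega_\nu(q)+\CO(|q|^3)$, where $\omega_\nu$ is a positive definite quadratic form. Let $\Lambda_\nu$ be the product of Lagrange polynomials of degree $r-1$ in $x-ry$ and in $y$ that equals $1$ at $p_\nu$ and $0$ at the other grid points.

For $\eta>0$, put $\tilde f_\nu=f_\nu+\eta f_0(p_\nu)\,\omega_\nu^3$. The fixed points of $W$ determine finitely many staircases of each $f_\nu$. Since $\tilde f_\nu\leq f_\nu$, property (P) shows that they persist for small $\eta$. Fix $\eta$ so small that $\widetilde T-S_0$ has $Z$ hyperbolic fixed points, where $\widetilde T=T_{\tilde f_{r^2}}\circ\cdots\circ T_{\tilde f_1}$. The components of $\{f_\nu=0\}$ are graphs over the whole $y$-axis. We may therefore also assume that every vertex of the perturbed staircases is interior to a compact arc of regular zeros of $\tilde f_\nu$ whose ends lie on opposite sides of $y=0$.

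For small $\rho>0$ and $p=(x,y)$, define
\begin{equation}\label{eq:F}
F(p)=\eta f_0(p)\,\Omega(p)^3+\rho^6\sum_{\nu=1}^{r^2}f_\nu\Big(\frac{p-p_\nu}{\rho}\Big)\Lambda_\nu(p)^5.
\end{equation}
Its degree is at most $10r$. Since $\deg f_\nu\leq4$, the $\nu$th term of the sum, with its factor $\rho^6$, is bounded by a constant times $\rho^2(\rho+|p-p_\nu|)^4|\Lambda_\nu(p)|^5$. We have the following estimates, with constants independent of $\rho$.
\begin{itemize}
\item[(i)] $\rho^{-6}F(p_\nu+\rho q)\to\tilde f_\nu(q)$ coefficientwise as $\rho\to0$. Indeed, the terms with index different from $\nu$ contribute $\CO(\rho)$.
\item[(ii)] If $C_0$ is a large constant and $d=|p-p_\nu|$ satisfies $C_0\rho\leq d\leq1/4$, then $F(p)<0$. Indeed, the first term of \eqref{eq:F} is at most $-cd^6$, with $c>0$, and the rest is $\CO(\rho^2d^4)$.
\item[(iii)] The coefficients of $F-\eta f_0\Omega^3$ are $\CO(\rho^2)$.
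\item[(iv)] $F<0$ for $0\leq y\leq r+2$ and $|x|$ larger than a constant. Indeed, as a polynomial in $x$, the first term of \eqref{eq:F} has leading term $-\eta x^{8r}$, and the rest has degree at most $5r-1$.
\end{itemize}

On the $j$th horizontal side, use the variable $t=(y-j)/\rho$. By (i), (ii) and (P), the passage near $p_\nu$ converges in $C^1$ to $T_{\tilde f_\nu}$, near the relevant values of $t$. Away from the grid points, $\eta f_0\Omega^3$ is a positive multiple of $f_0$. By (iii) and (P), the passage across a vertical side is then $y\mapsto y+1+\CO(\rho^2)$ in $C^1$, which converges to the identity in the variable $t$. Together with (iv), this shows that
\[
\frac{T_F(1+\rho t)-(r+1)}{\rho}\longrightarrow\widetilde T(t)
\]
in $C^1$ near the $Z$ fixed points. Hence $F$ is good for small $\rho$, with $S=r+\rho S_0$. By (i) and (iii), it also has the following property.
\begin{itemize}
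\item[$(*)$] Every vertex is interior to a compact arc of regular zeros whose ends lie on opposite sides of one of the lines $y=1,\ldots,y=r+1$.
\end{itemize}

Fix such a $\rho$ and put $F_1=F-\eta_1(x^2+y^2)^{6r}-\eta_2$, with $\eta_1,\eta_2>0$ small. Then $F_1$ has degree $12r$, is good, and satisfies $(*)$. By Sard's theorem, $\eta_2$ can be chosen so that $\{F_1=0\}$ is a finite union of disjoint nonsingular ovals.

\subsection*{Step 2. Joining the ovals}

Choose $y^*>r+4$ such that the line $y=y^*$ lies above all the ovals. For $j=1,\ldots,r+1$, take a long segment $\ell_j$ of small negative slope, close to the line $y=j$. By $(*)$, we may arrange that every oval containing a vertex passes through an interior point of some $\ell_j$. Take one more segment $\ell_0$ of negative slope that crosses all the others and the line $y=y^*$. After small translations, no segment contains a vertex, and the $Z$ staircases contain neither an end of a segment nor a point common to two segments.

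Let $e_j=0$ be a thin ellipse with major axis $\ell_j$, where $e_j$ is quadratic and positive outside the ellipse. Put
\[
F_2=(y^*-y)\,F_1\prod_{j=0}^{r+1}e_j,\qquad\deg F_2=14r+5\leq19r.
\]
Near a point where a horizontal side meets $\ell_j$, the ellipse consists of two decreasing graphs $x=a_-(y)$ and $x=a_+(y)$, with $a_-<a_+$. The orbit makes a short vertical step between them, with transition map $a_+^{-1}\circ a_-$. As the ellipse gets thinner, both graphs converge to $\ell_j$ in $C^1$, so this map tends to the identity in $C^1$. The same holds on vertical sides, with $x$ and $y$ exchanged. Thus $F_2$ is good if the ellipses are thin enough.

After small generic translations of the ellipses, the only real singularities of $\{F_2=0\}$ are transversal double points, each lying on an ellipse. By construction, one connected component $\CC$ of $\{F_2=0\}$ contains the line, all the ellipses and all the vertices.

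\subsection*{Step 3. Obtaining a single branch}

Each double point can be resolved into two disjoint arcs in two ways. Choose a resolution of $\CC$ with the least number of components. Exactly one component is unbounded, because $\CC$ has just two ends. If there were more than one component, the connectedness of $\CC$ would give a double point whose two arcs lie on different components, and changing the choice at that point would merge them. So the chosen resolution is a single unbounded curve.

We now realize this resolution by the classical method of small perturbations. By B\'ezout's theorem, each ellipse contains at most $38r$ double points, and a polynomial of degree less than $38r$ can take arbitrary values on them. Consider
\[
B=\sum_{j=0}^{r+1}B_j\prod_{l<j}e_l,\qquad\deg B_j<38r.
\]
At a double point lying on the $j$th ellipse and on no earlier one, the terms with index greater than $j$ vanish, while the factor multiplying $B_j$ does not. Choosing $B_0,B_1,\ldots$ in turn, we can thus prescribe the sign of $B$ at every double point, with $\deg B\leq41r$. Put
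\[
F_3=(1+x^2+y^2)^{14r}F_2+\e B,\qquad\deg F_3=42r+5\leq47r.
\]
For small $\e>0$, the Morse lemma shows that each double point is resolved according to the sign of $B$. We take the signs that give the chosen resolution.

To control the curve at infinity, write $F_3=A\cdot(y^*-y+\e B/A)$ outside a large square $(-b,b)^2$. Here $A$ has degree $42r+4$ and a negative definite leading form, so $B/A$ and its gradient are bounded there. Outside the square, $\{F_3=0\}$ therefore consists of two arcs close to $y=y^*$, and $F_3<0$ on the connected set
\[
D=\{y<y^*-1\}\setminus(-b,b)^2.
\]

Consequently $F_3$ is good, and all its vertices lie on one unbounded nonsingular component $\Sigma$ of $\{F_3=0\}$. Let $\Sigma^-$ be the zone containing $D$, and $\Sigma^+$ the other one. Each of the $Z$ staircases starts in $D$ and crosses $\Sigma$ exactly at its vertices. Hence, apart from the vertices, its horizontal sides lie in $\Sigma^-$ and its vertical sides in $\Sigma^+$.

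\subsection*{Step 4. Closing the staircases}

On $\Sigma^+$ and $\Sigma^-$, take respectively
\[
X^+=(0,1),\qquad X^-=\big(1+\kappa y-\sigma\kappa x,\;-\kappa x-\sigma(1+\kappa y)\big),\qquad\sigma=\frac{\kappa S}{2\pi},
\]
with $\kappa>0$ small. As $\kappa\to0$, $X^-\to(1,0)$ in $C^1$ on compact sets. By (P), the transition from $x=-b$ to $x=b$ converges to $T_{F_3}$ in $C^1$ near each $y_i$.

The field $X^-$ is a focus at $(0,-1/\kappa)$. If $\varrho$ is the distance to this point and $\vartheta$ is the clockwise angle around it, then $\log\varrho+\sigma\vartheta$ is constant along orbits. The orbit leaving $(b,y)$, with $y$ near $y_i+S$, makes almost a full turn inside $D$ and arrives at a point $(-b,y')$. Putting
\[
\alpha_\kappa(y)=\frac1{2\kappa}\log\big((1+\kappa y)^2+\kappa^2b^2\big),\qquad\beta_\kappa(y)=\frac S{2\pi}\arctan\frac{\kappa b}{1+\kappa y},
\]
we have
\[
\alpha_\kappa(y)+\beta_\kappa(y)=\alpha_\kappa(y')-\beta_\kappa(y')+S.
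\]
As $\kappa\to0$, $\alpha_\kappa(y)\to y$ and $\beta_\kappa\to0$ locally in $C^1$, so $y'\to y-S$ in $C^1$.

The first return map therefore converges to $T_{F_3}-S$ in $C^1$ near each $y_i$. For small $\kappa$ it has $Z$ hyperbolic fixed points, which correspond to $Z$ distinct hyperbolic crossing limit cycles. This proves Theorem \ref{real}. \qed

\medskip

The branch $\Sigma$ lies in a half-plane. Multiplying $F_3$ by linear factors that do not vanish on it, one obtains the same example with a curve of any larger degree. Thus Theorem \ref{main} also holds if the degree is required to be exactly $n$.

\end{document}
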